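\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Large outflow layers]{Large outflow layers and steady Prandtl expansions up to separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

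\begin{abstract}
We consider steady Navier--Stokes flows of small viscosity $\e$ in $(-L,0)\times(-1,1)$, with no slip on the walls $Y=\pm1$. For every smooth Euler flow $(u_e,v_e)$ with $u_e>0$, every smooth Prandtl layer $u_p$ that does not separate on $[-L,0]$, and every smooth $h$ with $h(\pm1)=0$, we construct solutions satisfying
$$
u^\e=u_e+u_p+O(\sqrt\e),\qquad v^\e=v_e+h(Y)e^{Xu_e(0,Y)/\e}+O(\sqrt\e)
$$
uniformly. None of $L$, $v_e$, $h$ has to be small, and $u_p$ need not be concave. Under two conditions on the Euler flow, both satisfied by every shear flow for every $L$, the solutions attain prescribed Dirichlet data at the ends of the channel.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega=(-L,0)\times(-1,1)$. We are concerned with solutions $\bu^\e=(u^\e,v^\e)$ of the steady Navier--Stokes system
\begin{equation}\label{NS}
\bu^\e\cdot\nabla\bu^\e+\nabla p^\e-\e\Delta\bu^\e=0,\quad \nabla\cdot\bu^\e=0\quad\text{in }\Omega,\qquad \bu^\e|_{Y=\pm1}=0.
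\end{equation}
The fluid enters at $X=-L$ and leaves at $X=0$. As $\e\to0$, one expects $\bu^\e$ to approach a steady Euler flow $\bu_e=(u_e,v_e)$, which slips along the walls. In Prandtl's theory, the horizontal velocity near $Y=\pm1$ is described, in the variable $y=(1\mp Y)/\sqrt\e$, by a solution $\bar u=\bar u^\pm(X,y)$ of
\begin{equation}\label{Prandtl}
\bar u\bar u_X+\bar v\bar u_y-\bar u_{yy}=(u_eu_{eX})(X,\pm1),\qquad \bar v=-\int_0^y\bar u_X,\qquad \bar u|_{y=0}=0.
\end{equation}

This description was first justified over a short moving plate, by Guo and Nguyen \cite{GN}. For a wall at rest, Guo and Iyer \cite{GI} treated shear Euler flows and small $L$. Gao and Zhang allowed nearly shear flows \cite{GZ1} and then general flows \cite{GZ2}, still for small $L$. They also reached arbitrary $L$ when the Euler flow is a shear and the layer is concave \cite{GZ1}. Iyer and Masmoudi \cite{IM} obtained a global result near the Blasius profile. We refer to \cite{GM} for forced periodic shear layers, to \cite{GX} for convergent nozzles, and to \cite{GLMZ} for short axisymmetric pipes.

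An outflow boundary carries a thinner layer, of width $\e$, studied by Temam and Wang \cite{TW}. Recently, Mazzucato, Wang, Wang, Wang and Wei \cite{MW} justified it for steady flows in a half-plane, when the suction speed dominates the amplitude of the layer. Guo and Yang \cite{GY} showed that the two layers can coexist. They constructed solutions of \eqref{NS} whose vertical velocity contains a term of the form $h(Y)e^{Xu_e/\e}$. Their two theorems require $h$ to be small and compactly supported. In addition, either $L$ and $v_e$ must be small, or $\bu_e$ must be a shear and the Prandtl layer concave.

The purpose of this article is to remove these restrictions. Let $\cS$ be the space of smooth functions on $[-L,0]\times[0,\infty)$ whose derivatives of all orders decay faster than any power of $y$. We assume only the following.
\begin{itemize}
\item[(A1)] $\bu_e\in C^\infty(\overline\Omega)$ is a steady Euler flow, $u_e>0$ in $\overline\Omega$, and $v_e|_{Y=\pm1}=0$.
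\item[(A2)] $\bar u^\pm$ solve \eqref{Prandtl}, $u_p^\pm:=\bar u^\pm-u_e(X,\pm1)\in\cS$, and there is no separation on $[-L,0]$: $\bar u^\pm>0$ for $y>0$, and $\bar u^\pm_y(X,0)>0$.
\item[(A3)] $h\in C^\infty([-1,1])$ and $h(\pm1)=0$.
\end{itemize}
See \cite{OS,GI2,WZ} for the existence and regularity of solutions of \eqref{Prandtl}. Put $u_p=\sum_\pm u_p^\pm(X,(1\mp Y)/\sqrt\e)$ and fix an integer $N\ge2$. In Section \ref{sec_app} we construct a Prandtl--Euler approximation $\bu_a=(u_a,v_a)$ and an outflow layer $\bu_r=(u_r,v_r)$, accurate to order $\e^N$. We write $\bu_s=\bu_a+\bu_r$.

\begin{theorem}\label{Thm1}
Let $L>0$ and assume {\rm(A1)--(A3)}. For all sufficiently small $\e>0$, the system \eqref{NS} has a solution $\bu^\e\in H^1(\Omega)\cap C(\overline\Omega)$ such that
\begin{equation}\label{main}
\|u^\e-u_e-u_p\|_\infty+\big\|v^\e-v_e-h(Y)e^{Xu_e(0,Y)/\e}\big\|_\infty\le C\sqrt\e .
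\end{equation}
More precisely, $\|\bu^\e-\bu_s\|_\infty\le C\e^{3/5}$. If $h\in C_c^\infty(-1,1)$, then $\|\bu^\e-\bu_s\|_\infty\le C\e^{N-1}$.
\end{theorem}

In this theorem the velocity on the two ends is determined only up to the stated error. The second result prescribes it exactly, as in \cite{GY}. Let $\cT$ consist of the $\zeta\in C^\infty(\overline\Omega)$ that vanish near the walls and near $X=0$, and consider the equation
\begin{equation}\label{limit}
\int_\Omega u_e^2\,\nabla q\cdot\nabla\Big(\frac{\bu_e\cdot\nabla\zeta}{u_e}\Big)=0 .
\end{equation}
We call $\bu_e$ \emph{nondegenerate} if $q=0$ is the only element of $H_0^1(\Omega)$ that satisfies \eqref{limit} for all $\zeta\in\cT$ with $\zeta|_{X=-L}=0$. This is uniqueness for the linearized Euler equations, with the velocity given at the inflow and its normal component given elsewhere.

\begin{theorem}\label{Thm2}
Assume {\rm(A1)--(A3)} and
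\begin{equation}\label{O}
|v_e(0,Y)|\le3u_e(0,Y)\quad\text{whenever }h(Y)\ne0 .
\end{equation}
Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $\bu_e=(u_e(Y),0)$ is a shear flow, and $L>0$ is arbitrary;
\item[(b)] the data are restricted to a sufficiently short interval $[-L,0]$;
\item[(c)] $\bu_e$ is nondegenerate.
\end{itemize}
Then the solution in Theorem \ref{Thm1} can be chosen so that
$$
\bu^\e|_{X=-L}=\bu_a|_{X=-L},\qquad \bu^\e|_{X=0}=(u_a+u_r,\ v_a+h)|_{X=0}.
$$
Here $u_r=O(\e^{3/4})$, and $u_r=O(\e)$ away from the walls.
\end{theorem}

\begin{remark}
The hypotheses of the two theorems of \cite{GY} fall under (b) and (a), respectively. The condition $h(\pm1)=0$ is necessary for \eqref{main}, because $v^\e=v_e=0$ on the walls. To our knowledge, Theorem \ref{Thm1} and Theorem \ref{Thm2}(a) are new even for $h=0$: they justify the Prandtl expansion on intervals of any length without concavity. Theorem \ref{Thm1} also allows an adverse pressure gradient.
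\end{remark}

\begin{remark}
We do not know whether Theorem \ref{Thm2} remains true without \eqref{O}, or for degenerate Euler flows. Some condition like \eqref{O} is to be expected. The outflow layer is an asymptotic suction profile, for which formal analysis \cite{HR} predicts neutral waves at large amplitude, and a tangential outer velocity could make such a wave stationary. We neither prove nor use this.
\end{remark}

The main task is a uniform estimate for the linearized equation. Let $\phi$ be the stream function of the remainder. Following \cite{GI,GZ1,GY}, we work with the quotient $q\approx\phi/u_a$, but we test with $e^{-KX}q$. For large $K$ this absorbs all the terms for which small $L$ or concavity was needed. The price is a large multiple of $\|q\|_{L^2}^2$. This term is compact, so it can be removed by passing to the linearized Euler equations. The terms containing $v_e$ are compact as well, because the derivative of $\phi$ along streamlines is better behaved than $\nabla\phi$. That observation was made, for small $L$, in \cite{GZ2}.

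A large outflow layer affects only vertical frequencies of size $1/\e$. As in the Evans function approach to noncharacteristic layers (see \cite{GMWZ}), its stability reduces to an ordinary differential equation. We show by a factorization that this equation has no nontrivial solution at any amplitude. Finally, our nonlinear estimate closes for remainders of size $o(\e)$. This is enough to let the outflow layer reach the corners.

Section \ref{sec_app} contains the construction of $\bu_a$ and $\bu_r$. The linear estimates occupy Section \ref{sec_est}, and the theorems are proved in Section \ref{sec_proof}.

\section{Construction of the approximate solution}\label{sec_app}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\Omega)$. Implicit constants do not depend on $\e$. Fix a smooth $\rho:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
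$$
d=1-Y^2,\qquad \kappa=\frac{d}{d+\sqrt\e}.
$$
A stream function $\psi$ has velocity $\bu[\psi]=(\psi_Y,-\psi_X)$, and $\bu_e=\bu[\psi_e]$. The equations in \eqref{NS} are equivalent to
$$
\cN(\psi):=\e\Delta^2\psi-\bu[\psi]\cdot\nabla\Delta\psi=0 .
$$
The Euler equation $\bu_e\cdot\nabla\Delta\psi_e=0$ gives $\Delta\bu_e=c_e\bu_e$, where $c_e=\Delta u_e/u_e$. Taking the divergence gives $\bu_e\cdot\nabla c_e=0$.

\subsection{Construction of $\psi_a$}
The scheme is the usual one; see \cite{GI2,GZ1,GY}. Since $L$ and $\bu_e$ are general here, we include the solvability of its two linear problems.

\begin{lemma}\label{lem_solv}
{\rm(i)} Given $F\in C^\infty(\overline\Omega)$ and $g^\pm\in C^\infty([-L,0])$, there is $\phi\in C^\infty(\overline\Omega)$ with $\bu_e\cdot\nabla(\Delta-c_e)\phi=F$ and $\phi|_{Y=\pm1}=g^\pm$.

{\rm(ii)} Given $f\in\cS$ and $g\in C^\infty([-L,0])$, there is a smooth $\varphi$ with $\varphi_y\in\cS$, $\varphi|_{y=0}=0$, $\varphi_y|_{y=0}=g$ and
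$$
\cP\varphi:=\bar u\varphi_{Xy}+\bar u_X\varphi_y+\bar v\varphi_{yy}-\bar u_y\varphi_X-\varphi_{yyy}=f .
$$
\end{lemma}

\begin{proof}
(i) Integrating along streamlines from $X=-L$, we obtain $G\in C^\infty(\overline\Omega)$ with $\bu_e\cdot\nabla G=F$. Extend $u_e>0$, $G$ and $g^\pm$ to a slightly longer rectangle. There the Dirichlet problem for $(\Delta-c_e)\phi=G$ is coercive, since $\int|\nabla\phi|^2+c_e\phi^2=\int u_e^2|\nabla(\phi/u_e)|^2$ on $H^1_0$. Its solution is smooth away from the new corners.

(ii) Subtracting $g(X)y\rho(y)$, we may assume $g=0$. Put $\varphi=\bar u\int_0^yr$. The coefficient of $\int_0^yr$ in $\cP\varphi$ is $\partial_y(\bar u\bar u_X+\bar v\bar u_y-\bar u_{yy})=0$. So the equation becomes
\begin{equation}\label{eq_r}
\bar u^4r_X-(\bar u^3r_y)_y+\bar u^3\bar vr_y+\bar u^2b\,r=\bar u^2f,\qquad b=2\bar u\bar u_X+2\bar v\bar u_y-3\bar u_{yy}.
\end{equation}
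Here $\bar u\sim y/(1+y)$, $|\partial_X^i\bar u|\lesssim\bar u$, $|\partial_X^i\bar v|\lesssim y$, and all derivatives of $b$ are bounded. Extend the coefficients and $f$ slightly to the left, keeping these bounds, with $f=0$ near the new endpoint.

We solve \eqref{eq_r} with zero initial data on $0<y<M$, with $r=0$ at $y=M$ and test functions free at $y=0$. Test with $wr$, where $w=(1+y)^m$, and integrate the $\bar v$ term by parts. This gives
$$
\partial_X\int\bar u^4r^2w+\int\bar u^3r_y^2w\lesssim\int\bar u^2r^2w+\int f^2w .
$$
By Hardy's inequality, $\int\bar u^2r^2w\le\sigma\int\bar u^3r_y^2w+C_\sigma\int\bar u^4r^2w$ for any $\sigma>0$, so Gronwall's lemma applies. The derivatives $\partial_X^ir$ have zero initial data. They obey the same estimate by induction on $i$, the commutators being controlled by the previous steps with a larger $m$. Galerkin's method with $m=0$ gives a solution for each $M$. The weighted estimates are uniform in $M$, so we may let $M\to\infty$.

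For $y\ge1$, the equation now gives rapid decay of all derivatives. Near $y=0$ the estimates give $|\partial_X^ir|\lesssim1/y$, and the weak formulation gives
$$
r_y=\bar vr+\bar u^{-3}\int_0^y\bar u^2\big[\bar u^2r_X+(b-\bar u^{-2}(\bar u^3\bar v)_y)r-f\big].
$$
Using this identity and its $X$ derivatives twice, we find that every $\partial_X^ir$ is continuous. The operator $G\mapsto\bar u^{-3}\int_0^y\bar u^2G$ preserves $C^k$, because $\bar u/y$ is smooth and positive. Hence $r\in\cS$.
\end{proof}

\begin{proposition}\label{prop_a}
There is $\psi_a\in C^\infty(\overline\Omega)$ such that $\bu_a=\bu[\psi_a]$ vanishes on the walls, $u_a=u_e+u_p+O(\sqrt\e)$, and, for all $i,j\ge0$,
\begin{equation}\label{adm}
u_a\gtrsim\kappa,\qquad|\partial_X^i\partial_Y^j(\psi_a-\psi_e)|\lesssim\sqrt\e\,(d+\sqrt\e)^{-j},\qquad|\cN(\psi_a)|\lesssim\e^N .
\end{equation}
\end{proposition}

\begin{proof}
With $\delta=\sqrt\e$, consider
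$$
\sum_{i=0}^{n+1}\delta^i\psi_e^i(X,Y)+\sum_\pm\sum_{i=0}^n\delta^{i+1}\psi_p^{i,\pm}\Big(X,\frac{1\mp Y}\delta\Big),\qquad \psi_e^0=\psi_e,\quad\psi_p^{i,\pm}\in\cS .
$$
We describe the lower wall and drop the sign; the upper wall is symmetric. Take $\psi_p^0=-\int_y^\infty u_p^-$. The no-slip condition asks that
$$
\psi_e^{i+1}(X,-1)=-\psi_p^i(X,0),\qquad\partial_y\psi_p^i(X,0)=-\partial_Y\psi_e^i(X,-1).
$$
For $i\geq1$, the terms of order $\delta^i$ in $\cN$ that contain no $\psi_p^j$ give $\bu_e\cdot\nabla(\Delta-c_e)\psi_e^i=F^i$. Here $F^i$ depends on the $\psi_e^j$ with $j<i$.

In the other terms, expand the $\psi_e^j$ in powers of $Y+1=\delta y$. The order $\delta^{-1}$ vanishes by \eqref{Prandtl}. The order $\delta^{i-1}$ gives $\partial_y\cP\varphi^i=f^i$ for $\varphi^i=\psi_p^i-\psi_p^i(X,0)$. Here $f^i\in\cS$ depends on the $\psi_e^j$ with $j\le i$ and the $\psi_p^j$ with $j<i$. Thus Lemma \ref{lem_solv} yields $\psi_e^1,\psi_p^1,\psi_e^2,\dots$ in turn.

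The remaining error on the walls is $O(\delta^{n+1})$ in $C^\infty$. We remove it with a cubic polynomial in $Y$ of that size. The residual is $O(\delta^{n-1})$, and we take $n=2N+1$. The derivative bounds in \eqref{adm} are immediate. Finally, $u_a=\bar u^\pm+O(d)$ near the walls and $u_a=u_e+O(\delta)$ away from them, which gives $u_a\gtrsim\kappa$.
\end{proof}

Only the conclusions of this proposition are used below, so the theorems hold for any $\psi_a$ that satisfies them. From \eqref{adm} and $\bu_a|_{Y=\pm1}=0$ we get
\begin{equation}\label{bounds}
|\partial_X^i\partial_Y^ju_a|\lesssim(d+\sqrt\e)^{-j},\qquad d^j|\partial_X^i\partial_Y^ju_a|\lesssim\kappa,\qquad d^j|\partial_X^i\partial_Y^jv_a|\lesssim d .
\end{equation}
Away from the walls, $\bu_a=\bu_e+O(\sqrt\e)$ in every $C^k$.

\subsection{Construction of $\psi_r$}
Fix $\gamma\in(0.74,0.75)$ and split
$$
h=h^\sharp+h^\flat,\qquad h^\flat=h\,\rho(d/\e^\gamma).
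$$
By (A3), the $j$-th derivatives of both parts are $O(d^{1-j})$. The part $h^\flat$ is treated in Section \ref{sec_proof}. The local thickness of the outflow layer and its stretched variable are
$$
\ell(Y)=\frac{\e}{u_a(0,Y)}\sim\frac\e\kappa,\qquad z=-\frac X\ell .
$$
On $\Sigma=\{d\ge\e^\gamma\}$ we have
\begin{equation}\label{ell}
\e\lesssim\ell\lesssim\e^{3/4},\qquad \ell/d\lesssim\e^{3/2-2\gamma}\ll1,\qquad d^j|\partial_Y^j\ell|\lesssim\ell .
\end{equation}
Let $m$ be a product of powers of $\e$, $\ell$ and $d$. We write $F\in S(m)$ if $F$ is supported in $\Sigma$ and
$$
|\partial_X^i\partial_Y^jF|\le C_{ij\theta}\,m\,\ell^{-i}d^{-j}e^{-\theta z}\qquad\text{for all }i,j\ge0,\ \theta<1 .
$$

\begin{proposition}\label{prop_r}
There is $\psi_r\in S(\ell d)$, supported in $\{X\ge-2\sqrt\e\}$, such that
$$
\psi_r+\ell h^\sharp e^{-z}\in S(\ell^2),\qquad -\psi_{rX}|_{X=0}=h^\sharp,\qquad|\cN(\psi_a+\psi_r)|\lesssim\e^N .
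$$
\end{proposition}

\begin{proof}
Let $P=\e(\partial_X^4-\ell^{-1}\partial_X^3)$, so that $Pe^{-z}=0$. For $F\in S(\e\ell^{-4}m)$ put
$$
G=-\frac1\e\int_X^0e^{(X-X')/\ell}F(X',Y)\,dX' .
$$
Let $G_3$ be the threefold integral of $G$ in $X$ starting from $-L$, and set $P^{-1}F=G_3-\ell G_{3X}(0,Y)e^{-z}$. Then $P^{-1}F\in S(m)$, $PP^{-1}F=F$, and $\partial_XP^{-1}F=0$ at $X=0$.

Define $M(\varphi)=\cN(\psi_a+\varphi)-\cN(\psi_a)-P\varphi$. Explicitly,
\begin{align*}
M(\varphi)={}&\e(2\varphi_{XXYY}+\varphi_{YYYY})-(u_a-u_a|_{X=0})\varphi_{XXX}-u_a\varphi_{XYY}\\
&-v_a\Delta\varphi_Y+\Delta\bu_a\cdot\nabla\varphi-\bu[\varphi]\cdot\nabla\Delta\varphi .
\end{align*}
Suppose $\varphi_1,\varphi_2\in S(\ell d)$ and $\varphi_1-\varphi_2\in S(m)$. By \eqref{bounds}, \eqref{ell} and $d\lesssim\kappa$, each term of $M(\varphi_1)-M(\varphi_2)$ lies in $S(\kappa\ell^{-2}d^{-1}m)=S(\e\ell^{-4}(\ell/d)m)$.

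Now let $\varphi^0=-\ell h^\sharp e^{-z}$ and $\varphi^{n+1}=\varphi^0-P^{-1}M(\varphi^n)$. By induction, $\varphi^{n+1}-\varphi^n\in S(\ell d(\ell/d)^{n+1})$. By \eqref{ell}, for large $n$,
$$
\cN(\psi_a+\varphi^n)-\cN(\psi_a)=M(\varphi^n)-M(\varphi^{n-1})=O(\e^N).
$$
Take $\psi_r=\rho(-X/\sqrt\e)\varphi^n$. The cutoff acts where $z\gtrsim\e^{-1/4}$, so its errors are exponentially small.
\end{proof}

We set $\bu_r=\bu[\psi_r]$ and $\psi_s=\psi_a+\psi_r$. Then
\begin{equation}\label{ur}
\begin{gathered}
|u_r|+\ell^2|\Delta u_r|\lesssim\ell e^{-z/2},\qquad|v_r|+\ell^2|\Delta v_r|\lesssim d\,e^{-z/2},\\
v_r=h^\sharp e^{-z}+O(\e^{3/4}).
\end{gathered}
\end{equation}

\section{Estimates for the remainder}\label{sec_est}

The function $\psi_s+\phi$ solves $\cN=0$ if and only if
\begin{equation}\label{rem}
\e\Delta^2\phi-\nabla\cdot(\bu_s\Delta\phi-\phi\Delta\bu_s)=-\cN(\psi_s)+\nabla\cdot(\bu[\phi]\Delta\phi).
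\end{equation}
We represent the left side by the form
$$
B(\phi,\zeta)=\e(\nabla^2\phi,\nabla^2\zeta)+(\bu_s\Delta\phi-\phi\Delta\bu_s,\nabla\zeta)=B_a(\phi,\zeta)+(\bF[\phi],\nabla\zeta).
$$
Here $B_a$ is the same form with $\bu_a$ in place of $\bu_s$, and
$$
\bF[\phi]=(F_1,F_2)=\bu_r\Delta\phi-\phi\Delta\bu_r .
$$
Put
$$
U=u_a+\e,\qquad \phi=Uq,\qquad W=e^{-KX},
$$
where $K$ will be fixed in Lemma \ref{lem_G}. The shift by $\e$ keeps $q$ in $H^2$. We treat two sets of boundary conditions at once, for Theorems \ref{Thm2} and \ref{Thm1} respectively:
\begin{itemize}
\item[(D)] $\cV=H_0^2(\Omega)$; in this case we assume \eqref{O}.
\item[(F)] $\cV=\{q\in H^2(\Omega):\ q=q_Y=0\text{ at }Y=\pm1,\ q_X|_{X=-L}=0,\ q|_{X=0}=0\}$.
\end{itemize}
Let $\Gamma$ be the union of the two ends of the channel. Define a norm on $\cV$ and an operator $\cL:\cV\to\cV^*$ by
$$
\|q\|_\cX^2=\|\nabla q\|^2+\e\|\sqrt U\nabla^2q\|^2+\|U\nabla q\|^2_{L^2(\Gamma)},\qquad\langle\cL q,p\rangle=B(Uq,Wp).
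$$
The dual norm is denoted by $\|\cdot\|_*$. We also write $[\phi]_\e=\|\nabla\phi\|+\sqrt\e\|\nabla^2\phi\|$. Hardy's inequality $\int(q/d)^2dY\lesssim\int q_Y^2\,dY$ will be used without comment.

We begin with some inequalities. The first is taken from \cite{GI,GZ1}, and the last uses the idea behind the horizontal Hardy inequality of \cite{GY}.

\begin{lemma}\label{lem_ineq}
For $G\in H^1(-1,1)$, $0<\sigma\le1$, $q\in\cV$ and $\phi=Uq$,
\begin{gather}
\int G^2\,dY\lesssim\sigma\e\int UG_Y^2\,dY+\sigma^{-2}\int U^2G^2\,dY\quad\text{for each }X,\label{Hardy}\\
[\phi]_\e\lesssim\|q\|_\cX,\label{phi}\\
\|\nabla q\|_{L^4}\lesssim\e^{-1/4}\|q\|_\cX,\label{L4}\\
\|e^{z/4}\ell^{-1}F_1\|+\|e^{z/4}d^{-1}F_2\|\lesssim\e^{-1/2}\|q\|_\cX .\label{F}
\end{gather}
\end{lemma}

\begin{proof}
By symmetry we consider only the lower wall. Let $\eta=\rho((1+Y)/(\sigma\sqrt\e))$. Hardy's inequality gives $\int(\eta G)^2\le4\int(1+Y)^2(\eta G)_Y^2$. We have $(1+Y)^2\lesssim\sigma\e U$ on the support of $\eta$, and $U\gtrsim\sigma$ where $d\gtrsim\sigma\sqrt\e$. This proves \eqref{Hardy}.

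The bound \eqref{phi} follows from $d|\nabla U|\lesssim1$ and $|\nabla U|+d|\nabla^2U|\lesssim\e^{-1/2}$.

For \eqref{L4}, take $\sigma=1$ and let $G$ be a component of $\nabla q$. Apply the three dimensional trace inequality $H^1\to L^4$ to $(\eta G)(X,|y'|-1)$, $y'\in\R^2$, on the plane $y'_2=0$. It gives
$$
\|\eta G\|_{L^4}^2\lesssim\int_\Omega(1+Y)\big(|\nabla(\eta G)|^2+(\eta G)^2\big)\lesssim\sqrt\e\|\sqrt U\nabla G\|^2+\e^{-1/2}\|G\|^2 .
$$
Where $U\sim1$, the same bound follows from Ladyzhenskaya's inequality.

Finally, $|q|\le|X||q_X(0,Y)|+|X|^{3/2}\|q_{XX}\|_{L^2_X}$. For $d\geq\e^\gamma$ we have $U\sim\kappa$, and therefore
$$
\ell^{-2}\|e^{-z/4}\phi\|_{L^2_X}\lesssim\kappa\ell^{-1/2}|q_X(0,Y)|+\kappa\|q_{XX}\|_{L^2_X}.
$$
The $L^2_Y$ norm of the right side is $O(\e^{-1/2})\|q\|_\cX$. With \eqref{ur} and \eqref{phi}, this proves \eqref{F}.
\end{proof}

The next lemma is the basic energy estimate. It uses no sign condition on $u_{aYY}$ or $u_{aX}$.

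\begin{lemma}\label{lem_G}
There are $K,c,C>0$ and $\chi=\chi(Y)\in C_c^\infty(-1,1)$ such that, for small $\e$, all $q\in\cV$ and $\phi=Uq$,
\begin{equation}\label{Garding}
B_a(\phi,Wq)\ge c\|q\|_\cX^2-C\big(\|q\|+\|\chi\,\bu_a\cdot\nabla\phi\|\big)\|q\|_\cX .
\end{equation}
The same $K,c,C,\chi$ work when the data are restricted to a shorter interval $[-L,0]$.
\end{lemma}

\begin{proof}
Let $I=\int W|\nabla q|^2$. Below, the constant in $O(I)$ does not depend on $K$, and $E$ denotes terms bounded by $C_K\sqrt\e\|q\|_\cX^2$.

\textbf{Step 1:} Viscous term.

By \eqref{phi}, the terms in which a derivative falls on $W$ are of type $E$. In $\e\int W\nabla^2(Uq):\nabla^2q$, so are the terms containing $U_X$ or $U_{XX}$, since these coefficients are $O(U)$. There remain $\e\int WU|\nabla^2q|^2$ and
\begin{align*}
&\e\int W\big[2U_Yq_Xq_{XY}+2U_{XY}qq_{XY}+2U_Yq_Yq_{YY}+U_{YY}qq_{YY}\big]\\
&\qquad=-\e\int W\big[U_{YY}q_X^2+2(U_{XY}q)_Yq_X+2U_{YY}q_Y^2+U_{YYY}qq_Y\big].
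\end{align*}
The last integral is $O(I)$ by \eqref{bounds}.

\textbf{Step 2:} Rayleigh term.

We have $u_a\Delta\phi-\phi\Delta u_a=\nabla\cdot(U^2\nabla q)-\e\Delta\phi$, and the last term contributes $E$. The multiplier is $(Wq)_X=W(q_X-Kq)$. We use
$$
q_X\nabla\cdot(U^2\nabla q)=\nabla\cdot(U^2q_X\nabla q)-\tfrac12U^2\partial_X|\nabla q|^2,
$$
together with $q_X=0$ at $X=-L$ and $q=q_Y=0$ at $X=0$. This gives
\begin{align*}
\big(\nabla\cdot(U^2\nabla q),(Wq)_X\big)={}&\frac12\int_\Gamma WU^2|\nabla q|^2+K\int WU^2\Big(q_X^2+\frac12|\nabla q|^2\Big)\\
&+\int WUU_X|\nabla q|^2-K^2\int WU^2qq_X .
\end{align*}
The third term is $O(I)$.

\textbf{Step 3:} Terms containing $v_a$.

We have
$$
v_a\Delta\phi-\phi\Delta v_a=v_aU\Delta q+2v_a\nabla U\cdot\nabla q+(v_a\Delta U-U\Delta v_a)q .
$$
Tested with $Wq_Y$, the last two terms give $O(I)$ by \eqref{bounds}. Since $q_Xq_Y=0$ on $\Gamma$, the first gives
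\begin{align*}
\int Wv_aU\Delta q\,q_Y={}&K\int Wv_aUq_Xq_Y-\int W(v_aU)_Xq_Xq_Y\\
&+\frac12\int W(v_aU)_Y(q_X^2-q_Y^2).
\end{align*}
The last two integrals are $O(I)$.

\textbf{Step 4:} Choice of $K$.

With $\Theta=Uq_X+v_aq_Y$, we have shown that
\begin{align*}
B_a(\phi,Wq)={}&\e\int WU|\nabla^2q|^2+\frac12\int_\Gamma WU^2|\nabla q|^2+K\int W\Big(\frac12U^2|\nabla q|^2+Uq_X\Theta\Big)\\
&-K^2\int WU^2qq_X+O(I)+E .
\end{align*}
Since $|v_a|\lesssim d$ and $U\gtrsim\kappa$, there is $d_0>0$ such that $|v_a|\le U$ for $d\le d_0$ and small $\e$. In that region $Uq_X\Theta\ge-\frac14U^2q_Y^2$. Choose $\chi=1$ on $\{d\ge d_0\}$. On this set,
$$
|\Theta|\lesssim|\chi\,\bu_a\cdot\nabla\phi|+|q|+\e|q_X| .
$$
By \eqref{Hardy},
$$
I\lesssim\sigma\e\int WU|\nabla^2q|^2+\sigma^{-2}\int WU^2|\nabla q|^2 .
$$
We choose $\sigma$ small, then $K$ large, then $\e$ small, and obtain \eqref{Garding}. No constant has used a lower bound on $L$.
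\end{proof}

We turn to the outflow layer. Its stability rests on the following lemma, in which $H$ is the amplitude and $D=\partial_z$.

\begin{lemma}\label{lem_ODE}
Let $k,b,H\in\R$ with $k\ne0$. Let $\Psi\in H^2(0,\infty)$ and $\omega=(D^2-k^2)\Psi$ satisfy
\begin{equation}\label{OS}
(D^2+D-k^2-ikb)\omega=ikHe^{-z}(\omega-\Psi),\qquad\Psi(0)=0 .
\end{equation}
Then $\Psi=0$ in each of the following cases:
\begin{itemize}
\item[(i)] $\Psi''(0)=0$;
\item[(ii)] $\Psi'(0)=0$, and either $H=0$ or $|b|\le3$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mu=\frac12+\sqrt{\frac14+k^2+ikb}$. Then $\mu^2-\mu=k^2+ikb$ and $\Re\mu>1$. Since $(2\Re\mu-1)\Im\mu=kb$, we also have $|\Im\mu|\le|kb|$. The operator on the left of \eqref{OS} is $(D+1-\mu)(D+\mu)$, and the right side lies in $e^{-z}L^2$. Variation of constants gives $e^z\omega\in H^2$, and so $\Psi\in H^4$.

(i) Here $\omega(0)=0$. Multiply \eqref{OS} by $e^z\bar\omega$, integrate, and take real parts. As $\int\Psi\bar\omega$ is real, we get $\int e^z(|\omega'|^2+k^2|\omega|^2)=0$. Hence $\omega=0$ and $\Psi=0$.

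(ii) Extend $\Psi$ by zero to an element of $H^2(\R)$, and put
$$
g=(D+\mu)\Psi,\qquad m(z)=-\int_z^\infty e^{\mu(z-t)}(\omega-\Psi)(t)\,dt .
$$
Then $g(0)=0$, $(D-\mu)m=\omega-\Psi$, and both $m$ and $e^{-z/2}m$ lie in $H^1(\R)$. On $z>0$, equation \eqref{OS} reads
$$
(D+1-\mu)\big[(D^2-k^2)g-ikHe^{-z}m\big]=0 .
$$
The bracket is in $L^2(0,\infty)$ and $\Re\mu>1$, so it vanishes. Multiplying it by $\bar g$ gives
\begin{equation}\label{gJ}
-\int_0^\infty(|g'|^2+k^2|g|^2)=ikHJ,\qquad J=\int_\R e^{-z}m\bar g .
\end{equation}
If $H=0$, then $g=0$. Otherwise, the imaginary part of \eqref{gJ} gives $\Re J=0$.

Let $\hat g$ be the unitary Fourier transform of $e^{-z/2}g$, and let $s=\frac12+i\xi$. Plancherel's theorem gives
$$
J=\int_\R\frac{k^2+1-s^2}{\mu^2-s^2}\,|\hat g|^2\,d\xi=\int_\R\frac{A}{A+\nu}\,|\hat g|^2\,d\xi,
$$
where $A=a-i\xi$, $a=k^2+\xi^2+\frac34$ and $\nu=\mu-1+ikb$. We have $\Re\nu>0$, $|\Im\nu|\le2|kb|$ and $a^2\ge(2|k\xi|+\frac34)^2\ge6|k\xi|$. Therefore, for $|b|\le3$,
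$$
\Re\big(A\,\overline{(A+\nu)}\big)=a^2+\xi^2+a\Re\nu-\xi\Im\nu>(6-2|b|)|k\xi|\ge0 .
$$
So $\Re J=0$ forces $g=0$. Since $\Psi(0)=0$, it follows that $\Psi=0$.
\end{proof}

For $Y_0\in[-1,1]$, let $(u_0,v_0)=\bu_e(0,Y_0)$ and $\bw(x)=(u_0,\,v_0+h(Y_0)e^{u_0x})$. On the strip $S_R=(-R,0)\times\R$, with coordinates $(x,y)$, define
\begin{align*}
B_{Y_0}(\Psi,Z)&=\int_{S_R}\nabla^2\Psi:\nabla^2Z+(\bw\Delta\Psi-\Psi\bw'')\cdot\nabla Z,\\
E_R(\Psi)&=\|\nabla^2\Psi\|^2_{L^2(S_R)}+\|\Psi_x(0,\cdot)\|^2_{L^2(\R)} .
\end{align*}
Let $\cV_R$ consist of the $\Psi\in H^2(S_R)$ with $\Psi=0$ at $x=0$, and with $\Psi_x=0$ there as well in case (D). Let $\cV_R^0$ be the subspace on which $\Psi=\Psi_x=0$ at $x=-R$, equipped with the $H^2$ norm.

\begin{lemma}\label{lem_frozen}
Given $R_0,\delta>0$, there is $R\ge R_0$ such that, for all $Y_0\in[-1,1]$ and $\Psi\in\cV_R$,
$$
\|\Psi_y\|^2_{L^2(S_{R_0})}\le\delta E_R(\Psi)+R\,\|B_{Y_0}(\Psi,\cdot)\|^2_{(\cV_R^0)^*} .
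$$
\end{lemma}

\begin{proof}
By Plancherel's theorem in $y$, it suffices to prove the inequality for single modes $\Psi(x)e^{iky}$, uniformly in $k$. For such a mode,
$$
E_R=\int_{-R}^0(|\Psi''|^2+2k^2|\Psi'|^2+k^4|\Psi|^2)+|\Psi'(0)|^2 .
$$
The left side is $k^2\int_{-R_0}^0|\Psi|^2$, which is at most $C_{R_0}\min(k^2,k^{-2})E_R$.

Suppose that the inequality fails for every large integer $R=n$, with data $Y_n,k_n,\Psi_n$ and $E_n(\Psi_n)=1$. Then $k_n$ stays in a compact subset of $\R\setminus\{0\}$, and the dual norms tend to zero. Along a subsequence, $(Y_n,k_n)\to(Y_0,k)$ and $\Psi_n$ converges weakly in $H^2_{\rm loc}$ to some $\Psi\in H^2(-\infty,0)$. By Rellich's theorem, $\Psi\ne0$.

The limit solves the homogeneous equation associated with $B_{Y_0}$. In case (F) it also satisfies the natural condition $\Psi''(0)=0$. In the variable $z=-u_0x$, the equation is \eqref{OS} with $k/u_0$ in place of $k$, $b=v_0/u_0$ and $H=h(Y_0)/u_0$. This contradicts Lemma \ref{lem_ODE}.
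\end{proof}

We shall prove the uniform estimate by contradiction. Call $(\e_n,q_n)$ a \emph{null sequence} if $q_n\in\cV$ and
$$
\e_n\to0,\qquad\|q_n\|_\cX=1,\qquad\|\cL q_n\|_*\to0 .
$$
In the next three lemmas we fix such a sequence, put $\phi_n=Uq_n$, and often omit the index $n$.

\begin{lemma}\label{lem_out}
We have $(\bF[\phi_n],\nabla(Wq_n))\to0$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} Reduction to a strip.

By \eqref{F} and \eqref{ell},
$$
|(\bF,\nabla(Wq))|\lesssim\e^{1/4}+\e^{-1/2}\|d\,e^{-z/4}q_Y\|_{L^2(\Sigma)} .
$$
Since $q_Y=0$ at $X=0$, we have $|q_Y|\le|X|^{1/2}\|q_{XY}\|_{L^2_X}$. Fix $d_1>0$. The region $\e^\gamma\le d\le d_1$ contributes at most
$$
C\e^{-1/2}\|d\,\ell\,q_{XY}\|_{L^2(\e^\gamma\le d\le d_1)}\lesssim\sup_{\e^\gamma\le d\le d_1}d\kappa^{-3/2}\lesssim d_1+\e^{3/8}.
$$
Likewise, the region $d\ge d_1$, $X<-R_0\e$ contributes $O(e^{-cR_0})$, with constants depending on $d_1$. It remains to treat the region $d\ge d_1$, $X>-R_0\e$, for fixed $d_1$ and $R_0$.

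Put $(x,y)=(X,Y)/\e$ and $\Phi(x,y)=\e^{-1/2}\phi(X,Y)$. On the part of $S_R$ where $d\ge d_1/2$, we have $E_R(\Phi)\le C$, with $C$ independent of $R$. As $\Phi=0$ at $x=0$, it follows that $\|\Phi\|_{H^2}\le C_R$ there. Moreover $\e^{-1/2}|q_Y|\lesssim\e^{-1}|\Phi_y|+|\Phi|$ and $dX\,dY=\e^2dx\,dy$. Thus it suffices to show that $\Phi_y\to0$ in $L^2(S_{R_0}\cap\{d\ge d_1\})$.

\textbf{Step 2:} Freezing the coefficients.

Fix $\delta>0$ and take $R$ from Lemma \ref{lem_frozen}. Choose $\theta\in C_c^\infty(-1,1)$ such that the functions $\theta_j(y)=\theta(\sqrt\e\,y-j)$ satisfy $\sum_j\theta_j^2=1$. We keep only those $j$ for which the support of $\theta_j$ meets $\{d\ge d_1\}$, and put $Y_j=j\sqrt\e$. Let $\bw_j$ be the field $\bw$ at $Y_0=Y_j$. On $S_R\cap\operatorname{supp}\theta_j$, \eqref{adm} and Proposition \ref{prop_r} give
$$
\bu_s=\bw_j+O(\sqrt\e),\qquad\e^2\Delta\bu_s=\bw_j''+O(\sqrt\e).
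$$
The derivatives of $\theta_j$ are also $O(\sqrt\e)$.

Given $Z_j\in\cV_R^0$, let $\zeta(X,Y)=\sqrt\e\sum_j(\theta_jZ_j)(x,y)$ and $\Lambda^2=\sum_j\|Z_j\|_{H^2}^2$. Then $\zeta/W\in\cV$ and $\|\zeta/W\|_\cX\lesssim\Lambda$. Changing variables in $B$, we find
$$
\sum_jB_{Y_j}(\theta_j\Phi,Z_j)=B(\phi,\zeta)+O_R(\sqrt\e)\Lambda=o(1)\Lambda .
$$
Hence $\sum_j\|B_{Y_j}(\theta_j\Phi,\cdot)\|^2_{(\cV_R^0)^*}\to0$. Also $\sum_jE_R(\theta_j\Phi)\le C+O_R(\sqrt\e)$. Applying Lemma \ref{lem_frozen} to $\theta_j\Phi$ and summing, we obtain
$$
\limsup\|\Phi_y\|^2_{L^2(S_{R_0}\cap\{d\ge d_1\})}\le C\delta .
$$
Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{lem_stream}
We have $\limsup\|\chi\,\bu_a\cdot\nabla\phi_n\|^2\le C\sqrt L$, where $C$ does not change when the data are restricted to a shorter interval. If $q_n\rightharpoonup0$ in $H^1$, then $\|\chi\,\bu_a\cdot\nabla\phi_n\|\to0$.
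\end{lemma}

\begin{proof}
Let $\xi\in H^2\cap H_0^1(\Omega)$ solve $\Delta\xi=\chi\,\bu_a\cdot\nabla\phi$. On a rectangle, $\|\nabla^2\xi\|=\|\Delta\xi\|\lesssim1$ and $\|\nabla\xi\|\le L\|\Delta\xi\|$. The quantity $m=\sup_X\|\nabla\xi(X,\cdot)\|_{L^2_Y}$ satisfies
$$
m^2\lesssim L^{-1}\|\nabla\xi\|^2+\|\nabla\xi\|\|\nabla^2\xi\|\lesssim L .
$$
If $q_n\rightharpoonup0$ in $H^1$, then $\xi_n\rightharpoonup0$ in $H^2$, and so $m\to0$. It therefore suffices to prove
\begin{equation}\label{goal}
\|\chi\,\bu_a\cdot\nabla\phi\|^2\lesssim m+o(1).
\end{equation}

Let $\zeta=\chi\xi$ and $r=\zeta\,[\rho(-X/\e)+\rho((X+L)/\e)]$. Since $\zeta=0$ on $\Gamma$,
$$
\|\nabla r\|+\e\|\nabla^2r\|\lesssim\sqrt\e\,m+\e .
$$
The function $(\zeta-r)/W$ lies in $H_0^2\subset\cV$ and is bounded in $\cX$. Hence $B(\phi,\zeta-r)\to0$. On the support of $\chi$, \eqref{phi} and \eqref{F} give
$$
|B(\phi,r)|\lesssim m+\sqrt\e,\qquad|(\bF,\nabla\zeta)|\lesssim\e^{-1/2}\|e^{-z/4}\nabla\zeta\|\lesssim m .
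$$
In addition, $\e(\nabla^2\phi,\nabla^2\zeta)=O(\sqrt\e)$ and $(\phi\Delta\bu_a,\nabla\zeta)=O(m)$. We conclude that $|(\Delta\phi,\bu_a\cdot\nabla\zeta)|\lesssim m+o(1)$.

Now integrate Rellich's identity
\begin{align*}
&\Delta\phi\,(\bu_a\cdot\nabla\zeta)+\Delta\zeta\,(\bu_a\cdot\nabla\phi)\\
&\quad=\nabla\cdot\big[(\bu_a\cdot\nabla\zeta)\nabla\phi+(\bu_a\cdot\nabla\phi)\nabla\zeta-(\nabla\phi\cdot\nabla\zeta)\bu_a\big]+O(|\nabla\bu_a||\nabla\phi||\nabla\zeta|).
\end{align*}
The integral of the right side is $O(m)$, because the norm of $\cX$ controls $\nabla\phi$ in $L^2(\Gamma\cap\operatorname{supp}\chi)$. Finally, $\Delta\zeta=\chi^2\bu_a\cdot\nabla\phi+O(m)$ in $L^2$. This proves \eqref{goal}.
\end{proof}

\begin{lemma}\label{lem_limit}
In case {\rm(F)}, $q_n\rightharpoonup0$ in $H^1$. The same holds in case {\rm(D)} if $\bu_e$ is nondegenerate. Every shear flow satisfying {\rm(A1)} is nondegenerate, for every $L$.
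\end{lemma}

\begin{proof}
\textbf{Step 1:} The limit equation.

Let $q$ be a weak limit of a subsequence. Then $\phi_n\rightharpoonup u_eq$ in $H^1$. Take $\zeta\in\cT$, with $\zeta|_{X=-L}=0$ in case (D). To make $\zeta$ admissible, put $t=X+L$, $\lambda(Y)=u_e(-L,Y)$ and
$$
r=\e\,\rho(4t/L)\,g(Y)\big(e^{-\lambda t/\e}-1\big),\qquad g=\lambda^{-1}(\zeta_X+K\zeta)|_{X=-L}.
$$
Then $(\zeta+r)/W$ belongs to $\cV$ and is bounded in $\cX$. So $B(\phi_n,\zeta+r)\to0$.

On the support of $r$ we have $\bu_r=0$ and $u_a=\lambda+O(\sqrt\e+t)$. It follows that
$$
\|\e r_{XX}+u_ar_X\|+\|r_Y\|+\|r_{YY}\|\lesssim\e,\qquad\|r_X\|+\|r_{XY}\|\lesssim\sqrt\e .
$$
Consequently,
$$
B(\phi_n,r)=(\phi_{nXX},\e r_{XX}+u_ar_X)-(\phi_{nY},(u_ar_X)_Y)+O(\sqrt\e)=O(\sqrt\e).
$$
Thus $B(\phi_n,\zeta)\to0$.

In $B(\phi_n,\zeta)$, integrate the term containing $\Delta\phi_n$ by parts once, using $\phi_{nX}=U_Xq_n$ at $X=-L$. With $\vartheta=\bu_e\cdot\nabla\zeta$, the limit is
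$$
\int_\Omega\nabla(u_eq)\cdot\nabla\vartheta+\int_\Omega\Delta u_e\,q\vartheta+\int_{X=-L}u_{eX}q\vartheta=0 .
$$
The left side equals $\int_\Omega u_e^2\nabla q\cdot\nabla(\vartheta/u_e)$, so $q$ satisfies \eqref{limit}. In case (D), nondegeneracy gives $q=0$.

In case (F), every $\vartheta\in\cT$ has the form $\bu_e\cdot\nabla\zeta$ with $\zeta\in\cT$: one integrates along streamlines from $X=0$. By density we may take $\vartheta=u_eq$. Then $\nabla q=0$, and so $q=0$.

\textbf{Step 2:} Shear flows.

Let $v_e=0$, and let $q\in H_0^1$ be as in the definition of nondegeneracy. Let $e(Y)$ be a Dirichlet eigenfunction, $-(u_e^2e')'=\nu^2u_e^2e$ with $\nu>0$, and put $a(X)=\int u_e^2qe\,dY$. By density in $Y$ we may take $\zeta=b(X)e(Y)$ in \eqref{limit}. This gives
$$
\int_{-L}^0(a'b''+\nu^2ab')=0
$$
for all smooth $b$ that vanish near $0$ and at $-L$. Hence $a'''=\nu^2a'$ and $a'(-L)=0$. Since $a(-L)=0$, the function $a$ is a multiple of $\cosh\nu(X+L)-1$. Since $a(0)=0$, it vanishes. The eigenfunctions are complete, so $q=0$.
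\end{proof}

\section{Proof of Theorems \ref{Thm1} and \ref{Thm2}}\label{sec_proof}

We work in case (F) under the hypotheses of Theorem \ref{Thm1}, and in case (D) under those of Theorem \ref{Thm2}.

\begin{proposition}\label{prop_lin}
For small $\e$, the operator $\cL:\cV\to\cV^*$ is invertible, and $\|q\|_\cX\lesssim\|\cL q\|_*$.
\end{proposition}

\begin{proof}
If the estimate fails, there is a null sequence. Along it $B(\phi_n,Wq_n)\to0$, so Lemmas \ref{lem_G} and \ref{lem_out} give
$$
c\le C\big(\|q_n\|+\|\chi\,\bu_a\cdot\nabla\phi_n\|\big)+o(1).
$$
In case (F), and in case (D) under (a) or (c), the right side tends to zero by Lemmas \ref{lem_limit} and \ref{lem_stream}. Under (b), we have $\|q_n\|\le L$, and Lemma \ref{lem_stream} bounds the right side by $C(L+L^{1/4})+o(1)$. The constants $c$ and $C$ are uniform as $L$ decreases. In each case we reach a contradiction.

For fixed $\e$, the operator $\cL$ is a compact perturbation of the coercive form $\e\int UW\nabla^2q:\nabla^2p$. It is therefore Fredholm of index zero, and the estimate implies that it is invertible.
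\end{proof}

\begin{proof}[Proof of Theorems \ref{Thm1} and \ref{Thm2}]
\textbf{Step 1:} The corners.

The part $h^\flat$ of the data is lifted by
$$
\phi_c=-X\,h^\flat(Y)\,\rho(-X/d).
$$
This function is supported in $\mathcal C=\{|X|\le2d\le4\e^\gamma\}$, a set of area $O(\e^{2\gamma})$. It satisfies $|\phi_c|\lesssim|X|d$, $|\nabla\phi_c|\lesssim d$ and $|\nabla^2\phi_c|\lesssim1$. Its velocity is $(0,h^\flat)$ at $X=0$ and vanishes on the rest of $\partial\Omega$.

On $\mathcal C$, \eqref{bounds} and \eqref{ur} give
$$
|\bu_s\Delta\phi_c-\phi_c\Delta\bu_s|\lesssim\kappa+d^2/\ell\lesssim\kappa\lesssim\e^{\gamma-1/2}.
$$
Also $\int_{\mathcal C}U^{-1}\lesssim\e^{1/2+\gamma}$. Using \eqref{L4}, we obtain for $p\in\cV$
$$
|B(\phi_c,Wp)|\lesssim\big(\e^{3/4+\gamma/2}+\e^{\gamma-1/2}|\mathcal C|^{3/4}\e^{-1/4}\big)\|p\|_\cX\lesssim\e^\beta\|p\|_\cX,
$$
where
$$
\beta=\tfrac52\gamma-\tfrac34\in\big(\tfrac{11}{10},\tfrac98\big).
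$$
Furthermore $[\phi_c]_\e\lesssim\e^{1/2+\gamma}\le\e^\beta$. If $h\in C_c^\infty(-1,1)$, then $\phi_c=0$ for small $\e$, and in that case we set $\beta=N$ instead.

\textbf{Step 2:} The fixed point.

We look for $\phi=\phi_c+Uq$ with $q\in\cV$ and
\begin{equation}\label{weak}
\langle\cL q,p\rangle=-B(\phi_c,Wp)-(\cN(\psi_s),Wp)-(\bu[\phi]\Delta\phi,\nabla(Wp))\quad\text{for all }p\in\cV .
\end{equation}
The first two terms on the right are $O(\e^\beta)\|p\|_\cX$. Ladyzhenskaya's inequality gives $\|\nabla\phi_1\|_{L^4}\lesssim\e^{-1/4}[\phi_1]_\e$. With \eqref{L4}, this yields
$$
|(\bu[\phi_1]\Delta\phi_2,\nabla(Wp))|\lesssim\e^{-1}[\phi_1]_\e[\phi_2]_\e\|p\|_\cX .
$$
Since $\beta>1$, Proposition \ref{prop_lin} and \eqref{phi} show that \eqref{weak} defines a contraction on a ball $\|q\|_\cX\le C\e^\beta$. Let $q$ be its fixed point.

Because $C_c^\infty(\Omega)\subset W\cV$, the function $\phi$ solves \eqref{rem}. Thus $\bu^\e=\bu[\psi_s+\phi]\in H^1(\Omega)$ solves \eqref{NS} with a suitable pressure. In case (D), $Uq\in H_0^2$, so $\bu^\e$ has the boundary values stated in Theorem \ref{Thm2}. The bounds on $u_r$ follow from \eqref{ur} and \eqref{ell}.

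\textbf{Step 3:} The uniform bound.

We first obtain a H\"older bound with polynomial loss, by Widman's hole-filling argument \cite{Wi}. Let $a=UW$. Sobolev's inequality and \eqref{weak} give
\begin{equation}\label{reg}
\Big|\int a\,\nabla^2q:\nabla^2p\Big|\le\e^{-C}\|p\|_{W^{2,4/3}}\quad\text{for }p\in\cV,\qquad\|q\|_{H^2}\le\e^{-C}.
\end{equation}
In case (F), reflect $q$ evenly across $X=-L$ and oddly across $X=0$, and reflect $a$ evenly. Then \eqref{reg} holds locally in the strip $\R\times(-1,1)$, for all test functions clamped on the walls. In both cases we now have a clamped problem in a convex domain, and we extend $q$ by zero outside it.

Let $B_r$ be a ball of radius $r\le\e^2$ centered in the closed domain. Since $a\geq\e$ and $|\nabla a|\lesssim\e^{-1/2}$, the values of $a$ on the part of $B_{4r}$ in the domain are comparable. Test with $\eta(q-P)$, where $\eta$ is a cutoff equal to $1$ on $B_r$ and supported in $B_{2r}$. If $B_{2r}$ lies in the domain, $P$ is the affine function given by Poincar\'e's inequality on $B_{4r}\setminus B_r$. Otherwise $P=0$; then $q$ vanishes on a fixed fraction of this annulus, and Poincar\'e's inequality still applies. For $e(r)=\int_{B_r}|\nabla^2q|^2$ we obtain
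$$
e(r)\le C\big(e(4r)-e(r)\big)+\e^{-C}r^{1/2}.
$$
Iteration gives $e(r)\le\e^{-C}r^{2\alpha}$, with $\alpha>0$ independent of $\e$. By Morrey's lemma, $\|\nabla(Uq)\|_{C^\alpha(\overline\Omega)}\le\e^{-C}$.

In two dimensions, $\|G\|_\infty\lesssim|\log r|^{1/2}\|G\|_{H^1}+r^\alpha\|G\|_{C^\alpha}$ for small $r$. Take $G=\nabla(Uq)$ and let $r$ be a large power of $\e$. By \eqref{phi},
$$
\|\nabla(Uq)\|_\infty\lesssim\e^{\beta-1/2}|\log\e|^{1/2}.
$$
Since $\beta>11/10$ and $\|\nabla\phi_c\|_\infty\lesssim\e^\gamma$, we get $\|\bu^\e-\bu_s\|_\infty\lesssim\e^{3/5}$. For compactly supported $h$ we get the bound $\e^{N-1}$.

It remains to deduce \eqref{main}. By Proposition \ref{prop_a} and \eqref{ur},
$$
u_s=u_e+u_p+O(\sqrt\e),\qquad v_s=v_e+h\,e^{Xu_a(0,Y)/\e}+O(\sqrt\e).
$$
Finally, the mean value theorem and \eqref{adm} give
$$
|h|\,\big|e^{Xu_a(0,Y)/\e}-e^{Xu_e(0,Y)/\e}\big|\lesssim\frac{d\,|u_a-u_e|(0,Y)}{\kappa}\lesssim\sqrt\e .
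$$
This completes the proof of both theorems.
\end{proof}

\end{document}
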